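\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent\it Proof. \rm}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{Wiener's criterion for parabolic equations in non-divergence form
with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Dirichlet problem in an arbitrary bounded open subset of
space-time for a uniformly parabolic operator in non-divergence form with
measurable coefficients. We give a necessary and sufficient condition, of
Evans--Gariepy type, for a boundary point to be regular. It is stated in terms
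of the fundamental solution normalized by a measure-valued solution of the
adjoint equation, and it requires neither uniqueness for the martingale problem
nor existence of transition densities. We also obtain two-sided capacitary
bounds for hitting probabilities and an estimate of the modulus of continuity
of solutions at the boundary.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{{\em Key words or phrases:} Wiener criterion, Non-divergence form
operator, Regular boundary point, Capacity, Adjoint solution, Time reversal.}}

\section{Introduction}

This paper concerns the boundary behaviour of solutions of parabolic equations
in non-divergence form. Let $d\ge1$ and let $a$ be a Borel function on
$\R^{d+1}$ with values in the symmetric $d\times d$ matrices such that
\begin{equation}\label{ell}
\nu|\xi|^2\le\sum_{i,j=1}^d a_{ij}(t,x)\xi_i\xi_j\le\nu^{-1}|\xi|^2,
\qquad \xi\in\R^d,
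\end{equation}
for some $\nu\in(0,1]$. Nothing else is assumed about $a$. Put
\[
\LL=\frac{\partial}{\partial t}+\frac12\sum_{i,j=1}^d a_{ij}(t,x)
\frac{\partial^2}{\partial x_i\partial x_j}
\]
(the substitution $t\mapsto-t$ gives the forward equation). For a bounded open
set $\Omega\subset\R^{d+1}$ and $\varphi\in C(\partial\Omega)$ consider the
problem
\begin{equation}\label{dir}
\LL u=0\quad\mbox{in }\Omega,\qquad u=\varphi\quad\mbox{on }\partial\Omega .
\end{equation}
A point $z_0\in\partial\Omega$ is regular if, for every $\varphi$, the
generalized solution of (\ref{dir}) tends to $\varphi(z_0)$ at $z_0$. The
problem is to characterize such points by a capacitary test.

For the heat equation, Landis \cite{Landis} gave a test in terms of equilibrium
potentials. The exact analogue of Wiener's test states that $z_0$ is regular if
and only if
\begin{equation}\label{EG}
\sum_{k\ge1}\lambda^k\,\Cp\big(\{\zeta\notin\Omega:
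\lambda^k\le p(z_0,\zeta)\le\lambda^{k+1}\}\big)=\infty ,
\end{equation}
where $\lambda>1$, $p$ is the heat kernel and $\Cp$ is the thermal capacity.
Necessity is due to Lanconelli \cite{Lanc} and sufficiency to Evans and Gariepy
\cite{EG}. The test was extended to smooth coefficients in \cite{GL}, to
divergence form operators with $C^1$-Dini coefficients in \cite{FGL}, and
recently to a class of Kolmogorov operators in \cite{Gar}.

For {\em elliptic} operators in non-divergence form with continuous
coefficients, a Wiener test was found by Bauman \cite{Bauman}. As far as we
know, its parabolic counterpart has remained open. Sufficient conditions of
measure density type are known for measurable coefficients (see \cite{CDK}). The
closest result is that of Jung, Kim and Lee \cite{JKL}, which sharpens
\cite{LTU}. They treat coefficients with Dini mean oscillation in $x$, for which
the fundamental solution has two-sided Gaussian bounds, and obtain one necessary
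and one sufficient condition. The two conditions involve the exponents in the
upper and the lower bound, and they coincide when these exponents are equal.

Under (\ref{ell}) alone, even the formulation of a test requires some changes.
Firstly, there may be no fundamental solution: transition probabilities can be
singular with respect to the Lebesgue measure, even for continuous $a$ (see
\cite{FK}). Secondly, the thermal capacity has the wrong null sets. In the
classical example $a=\mathrm{Id}+\kappa|x|^{-2}x\otimes x$ with $d\ge2$ and
$\kappa>d-2$, the radial part of the diffusion is a multiple of a Bessel process
of dimension less than $2$. Thus the time axis is hit, although its thermal
capacity is zero. Finally, the martingale problem may have many solutions (see
\cite{Nad}).

In view of the last fact we fix an arbitrary diffusion $(X,P_z)$,
$z\in\R^{d+1}$, associated with $\LL$ (see Section \ref{ss21}). We write
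$Z_t=(t,X_t)$, and by the generalized solution of (\ref{dir}) we mean
\begin{equation}\label{sol}
H_\Omega\varphi(z)=E_z\varphi(Z_\tau),\qquad
\tau=\inf\{t>s:Z_t\notin\Omega\},\quad z=(s,x)\in\Omega .
\end{equation}
If $a$ is continuous, or has Dini mean oscillation in $x$, then the diffusion is
unique (see \cite{SV,KrV}) and (\ref{sol}) is the Perron--Wiener solution.

In place of the Lebesgue measure we use a family of doubling measures
$(W_t)_{t\in\R}$ which is carried along by the diffusion, and so solves the
adjoint equation. The transition probabilities have a continuous density $q$
with respect to this family:
\[
P_z(X_t\in dy)=q(z,(t,y))\,W_t(dy).
\]
Let $\Cp$ denote the capacity defined by the kernel $q$, and put
\begin{equation}\label{defI}
I(z,A)=\int_0^\infty\Cp\big(A\cap\{q(z,\cdot)\ge r\}\big)\,dr .
\end{equation}
We prove that for every $z=(s,x)$ and every $\sigma$-compact $A\subset\R^{d+1}$,
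\begin{equation}\label{hit}
c\min\{1,I(z,A)\}\le P_z(Z_t\in A\mbox{ for some }t>s)\le I(z,A),
\end{equation}
where $c>0$ depends only on $d$ and $\nu$. From this we deduce our main result
(Theorem \ref{wiener}): $z_0\in\partial\Omega$ is regular if and only if
\begin{equation}\label{test}
\sum_{k\ge1}\lambda^k\,\Cp\big(\{\zeta\notin\Omega:
\lambda^k\le q(z_0,\zeta)\le\lambda^{k+1}\}\big)=\infty .
\end{equation}
We also estimate the modulus of continuity of $H_\Omega\varphi$ at $z_0$ by
means of $I$. For estimates of this kind for the heat equation and under
Gaussian bounds see \cite{Kim,LTU,JKL}. If a positive continuous fundamental
solution exists, it can be used in place of $q$. In particular, for the
non-divergence operators considered in \cite{JKL} we get a single condition
which is both necessary and sufficient.

Normalization by an adjoint solution goes back to Bauman. The family $W$ and the
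bounds for $q$ are due to Escauriaza \cite{Esc}. We need these bounds for an
arbitrary Markov solution of the martingale problem, so we derive them in
Section \ref{sec2} from the Krylov--Safonov theorem. Equilibrium measures are
obtained by penalization of an obstacle problem, as in \cite{BL,Klim}. The lower
bound in (\ref{hit}) is proved by the second moment method, whose use for Wiener
tests goes back to Lamperti \cite{Lamp} (see also \cite{BPP}).

The main difficulty is that the level sets of $q(z_0,\cdot)$ all accumulate at
$z_0$, and that Gaussian bounds with different exponents do not locate them
precisely enough. We do not try to locate them. Instead we show that visits to
different level sets are nearly independent. Passages from a low level to a high
one are controlled by time reversal (Lemma \ref{up}). Passages from a high level
to a low one are controlled by Lemma \ref{down}, which is the key estimate. The
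equation enters the proofs only through the exit bound (\ref{exit}) and Theorem
\ref{KS}.

We use the following notation. $B(x,r)$ is the open ball in $\R^d$. For
$z=(s,x)$ we put $|z|=\max\{|s|^{1/2},|x|\}$ and $Q(z,r)=\{z':|z'-z|<r\}$. The
law of $X_t$ under $P_z$ is denoted by $P(z;t,\cdot)$. For
$A\subset\R^{d+1}$,
\[
e_A(z)=P_z(Z_t\in A\mbox{ for some }t>s).
\]
The letters $c,C$ stand for positive constants which depend only on $d,\nu$ and
may change at each occurrence. The exponents $\alpha,\gamma,N$ also depend only
on $d,\nu$.

\section{Preliminary results}\label{sec2}

\subsection{Diffusions and the normalized fundamental solution}\label{ss21}

Let $X$ be the canonical process on $C(\R,\R^d)$.
\medskip\\
{\em Definition.} A Markov family $\{P_z:z=(s,x)\in\R^{d+1}\}$ is a diffusion
associated with $\LL$ if
\begin{enumerate}
\item[(a)] $P_z(X_t=x\mbox{ for }t\le s)=1$, and
$f(Z_t)-\int_s^t\LL f(Z_\theta)\,d\theta$, $t\ge s$, is a $P_z$-martingale for
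every smooth $f$ with compact support,
\item[(b)] the map $z\mapsto P_z$ is weakly continuous.
\end{enumerate}

Such families exist. One approximates $a$ almost everywhere by smooth
coefficients satisfying (\ref{ell}) and passes to a subsequence, using the
estimates of Krylov and of Krylov and Safonov (see \cite{Kr,Bass}). We fix one
family for the rest of the paper. By (b), $Z$ is a Feller process, so the strong
Markov property and Blumenthal's zero-one law hold. Since $X$ is a continuous
martingale with bounded diffusion matrix,
\begin{equation}\label{exit}
P_{s,x}\Big(\sup_{s\le\theta\le t}|X_\theta-x|\ge R\Big)
\le C\exp\Big(-\frac{cR^2}{t-s}\Big).
\end{equation}

\begin{theorem}[Krylov--Safonov]\label{KS}
Let $z=(s,x)$, $z'=(s',x')$ and let $A\subset\R^d$ be a Borel set.
\begin{enumerate}
\item[\rm(i)] If $K\ge1$, $|x-x'|\le K\rho$ and both $s'-s$ and $t-s'$ belong to
$[\rho^2/K,K\rho^2]$, then $P(z';t,A)\le C_KP(z;t,A)$.
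\item[\rm(ii)] If $t-s=r^2>0$ and $|z'-z|\le r/2$, then
\[
|P(z';t,A)-P(z;t,A)|\le C(|z'-z|/r)^\alpha P((s-r^2,x);t,A).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $g\ge0$ be bounded and continuous. The function $u(z)=E_zg(X_t)$ is
continuous, and $u(Z_\theta)$ is a martingale up to time $t$. By (a), $u$
satisfies the two Pucci extremal inequalities in the viscosity sense. The
Harnack inequality and the H\"older estimate (see \cite{KrS}, and \cite{Wang,IS}
for viscosity solutions) give (i) and (ii) with $g$ in place of $\mathbf 1_A$.
As $g$ is arbitrary, the same inequalities hold for the measures.
\end{proof}

\begin{lemma}\label{ball}
If $t-s=R^2$, $0<r\le R$ and $|x-y|\le KR$, then
\[
P((s,x);t,B(y,r))\ge c_K(r/R)^\gamma ,
\]
where $\gamma$ does not depend on $K$.
\end{lemma}
\begin{proof}
By (\ref{exit}) there is $\varepsilon\in(0,1/2]$, depending only on $d,\nu$,
such that $P(z_0;t,B(y,r))\ge1/2$, where $z_i=(t-4^i\varepsilon^2r^2,y)$. Let
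$m$ be the largest integer with $4^m\varepsilon^2r^2\le R^2/4$. Then
$0\le m\le\log_2(R/r)+C$. Apply Theorem \ref{KS}(i) to the pairs $z_{i+1},z_i$
with $i<m$, and then once to $(s,x),z_m$. Only the last constant depends on $K$.
\end{proof}

The choice of a maximizing scale in the next proof is a device of Fabes and
Safonov \cite{FS}.

\begin{proposition}\label{W}
There are nonzero Radon measures $W_t$, $t\in\R$, on $\R^d$ such that
\begin{equation}\label{inv}
\int P((s,x);t,\cdot)\,W_s(dx)=W_t,\qquad s<t,
\end{equation}
\begin{equation}\label{dbl}
W_{t'}(B(y,2r))\le CW_t(B(y,r)),\qquad |t-t'|\le4r^2,\ y\in\R^d .
\end{equation}
\end{proposition}
\begin{proof}
Let $R^2=n\in\mathbb N$, $n\ge4$, and let $V_t=P((-n,0);t,\cdot)$ for $t>-n$.
Fix $|y|\le R$, $|t|\le R^2/2$ and $r\le R/2$, and put
\[
M(\rho)=\sup\{V_{t'}(B(y,\rho)):|t'-t|\le\rho^2,\ t'>-n\}\le1 .
\]
We claim that
\begin{equation}\label{claim}
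M(4r)\le CV_t(B(y,r)).
\end{equation}
Choose $\rho\ge4r$ such that $M(\rho')\le2(\rho'/\rho)^\gamma M(\rho)$ for all
$\rho'\ge4r$. If $\rho\ge R/4$, then $M(4r)\le C(r/R)^\gamma$, and (\ref{claim})
follows from Lemma \ref{ball}. Otherwise $t_1=t-2\rho^2>-n$. By the Markov
property at time $t_1$ and (\ref{exit}), for $K\ge2$ we have
\[
M(\rho)\le V_{t_1}(B(y,K\rho))+C\sum_{i\ge0}e^{-c4^iK^2}M(2^{i+1}K\rho).
\]
By the choice of $\rho$, the last term is at most $M(\rho)/2$ once $K=K(d,\nu)$
is large. Hence $V_{t_1}(B(y,K\rho))\ge M(\rho)/2$, and Lemma \ref{ball} gives
\[
V_t(B(y,r))\ge c(r/\rho)^\gamma M(\rho)\ge cM(4r).
\]
This proves (\ref{claim}).

Put $W^n_t=V_t/V_0(B(0,1))$. For fixed $s$ and large $n$ we have
$W_s^n(B(0,\rho))\le C_s(1+\rho)^N$ for all $\rho$. Indeed, for $\rho\le2R$ this
follows by iterating (\ref{claim}), and for $\rho>2R$ from the bound
$V_0(B(0,1))\ge cR^{-\gamma}$. Pass to a subsequence along which $W^n_{-m}$
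converges vaguely for each $m\in\mathbb N$. If $g$ is continuous with compact
support, then $x\mapsto E_{s,x}g(X_t)$ is continuous and has Gaussian decay.
Therefore $W^n_t$ converges vaguely for every $t$, and the limits satisfy
(\ref{inv}). They satisfy (\ref{dbl}) by (\ref{claim}), and the closed unit ball
has $W_0$-measure at least $1$.
\end{proof}

We fix such a family and write $v(z,r)=W_s(B(x,r))$ for $z=(s,x)$. By
(\ref{dbl}), each $W_t$ has full support and
\begin{equation}\label{vol}
v(z',R)\le C\Big(1+\frac{R+|z-z'|}{r}\Big)^Nv(z,r)
\end{equation}
for all $z,z',r,R$. Like every nonzero doubling measure on $\R^d$, $W_t$ has no
atoms and has infinite mass.

\begin{proposition}\label{kernel}
There is a function $q(z,\zeta)$ of $z=(s,x)$ and $\zeta=(t,y)$, continuous for
$s<t$ and equal to zero for $s\ge t$, such that
$P(z;t,dy)=q(z,(t,y))W_t(dy)$ for $s<t$. If $r^2=t-s>0$ and $D=|x-y|^2/r^2$,
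then
\begin{equation}\label{gauss}
\frac{c\,e^{-CD}}{v(z,r)}\le q(z,\zeta)\le\frac{C\,e^{-cD}}{v(z,r)},
\end{equation}
and the same bounds hold with $v(\zeta,r)$ in place of $v(z,r)$. Moreover, for
$s<\theta<t$,
\begin{equation}\label{CK}
\int q((s,w),\zeta)\,W_s(dw)=1,\qquad
q(z,\zeta)=\int q(z,(\theta,w))\,q((\theta,w),\zeta)\,W_\theta(dw),
\end{equation}
and if $|z'-z|\le\delta$, $|\zeta'-\zeta|\le\delta$ with $\delta\le r/4$, then
\begin{equation}\label{hold}
|q(z',\zeta)-q(z,\zeta)|+|q(z,\zeta')-q(z,\zeta)|
\le C(\delta/r)^\alpha/v(z,r).
\end{equation}
\end{proposition}
\begin{proof}
By (\ref{vol}), the two forms of (\ref{gauss}) are equivalent up to a change of
the constants.
\medskip\\
{\em Step 1. Upper bound.} By Theorem \ref{KS}(i),
$P(z;t,\cdot)\le CP((s-r^2,w);t,\cdot)$ for $w\in B(x,r)$. Integrating with
respect to $W_{s-r^2}$ and using (\ref{inv}) and (\ref{dbl}) we get
\begin{equation}\label{diag}
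P(z;t,\cdot)\le CW_t/v(z,r).
\end{equation}
Now let $A\subset B(y,r)$ and $|x-y|\ge2r$. Put $s_i=t-2^{-i}r^2$ and
\[
G_i=\{|X_{s_{i+1}}-X_{s_i}|\ge\kappa2^{-i/4}|x-y|\},\qquad i\ge0,
\]
where $\kappa>0$ is such that $\kappa\sum_i2^{-i/4}<1/2$. If $X_t\in A$, then
some $G_i$ occurs, and $P_z(G_i)\le C\exp(-c2^{i/2}D)$ by (\ref{exit}). The
Markov property at time $s_{i+1}$, (\ref{diag}) and (\ref{vol}) give
\[
P_z(G_i,\,X_t\in A)\le C\,2^{iN/2}\frac{W_t(A)}{v(z,r)}
E_z\big[\mathbf 1_{G_i}(1+|X_{s_{i+1}}-x|/r)^N\big].
\]
The expectation is at most $CP_z(G_i)^{1/2}$. Summing over $i$ we obtain the
upper bound in (\ref{gauss}) for $W_t$-a.e.\ $y$.
\medskip\\
{\em Step 2. Lower bound.} Let $\rho^2=r^2/2$, $s'=t-\rho^2$, $s''=t-\rho^2/2$
and $A\subset B(y,\rho)$. We have $W_t(A)=\int P((s'',w);t,A)W_{s''}(dw)$. By
Step 1 and (\ref{vol}), the region $|w-y|\ge K\rho$ contributes at most
$W_t(A)/2$ if $K=K(d,\nu)$ is large. On the remaining region we use Theorem
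\ref{KS}(i). This yields
\[
P((s',x');t,A)\ge cW_t(A)/v(\zeta,r),\qquad x'\in B(y,\rho).
\]
Next, divide $[s,s']$ into $m=\lceil1+2D\rceil$ equal parts, and apply Lemma
\ref{ball} to $m$ balls of radius $\rho/\sqrt m$ whose centres are equally
spaced on the segment from $x$ to $y$. We get
$P(z;s',B(y,\rho))\ge c^m\ge ce^{-CD}$. The two estimates give the lower bound
in (\ref{gauss}) for $W_t$-a.e.\ $y$.
\medskip\\
{\em Step 3. Continuity.} We use an oscillation argument as in \cite{FSt}. Fix
$z$, let $g_\theta$ be the density of $P(z;\theta,\cdot)$ with respect to
$W_\theta$, and let $s',\rho$ be as in Step 2. By (\ref{diag}) and (\ref{inv}),
$0\le g_\theta\le b:=C/v(z,r)$ a.e.\ for every $\theta\ge s'$. For $\delta>0$
put
\[
\omega(\delta)=\sup_\theta\operatorname*{ess\,sup}_{B(y,\delta)}g_\theta
-\inf_\theta\operatorname*{ess\,inf}_{B(y,\delta)}g_\theta ,
\]
where $\theta>s'$, $|\theta-t|<\delta^2$, and the essential bounds refer to
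$W_\theta$. Let $\delta\le\rho/2$ and $t_1=t-2\delta^2$. If
$|\theta-t|<\delta^2$, $A\subset B(y,\delta)$ and $W_\theta(A)>0$, then the
$W_\theta$-average of $g_\theta$ over $A$ equals $\int g_{t_1}\,d\pi$, where
\[
\pi(dw)=W_\theta(A)^{-1}P((t_1,w);\theta,A)\,W_{t_1}(dw).
\]
By (\ref{inv}), $\pi$ is a probability measure. By Steps 1 and 2, it dominates
$c_0$ times the normalized restriction of $W_{t_1}$ to $B(y,\delta)$, where
$c_0=c_0(d,\nu)>0$, and $\pi(|w-y|\ge m\delta)\le Ce^{-cm^2}$. Comparing two
such averages we find, for $K\ge2$,
\[
\omega(\delta)\le(1-c_0)\,\omega(K\delta)
+C\sum_{i\ge0}e^{-c4^iK^2}\omega(2^{i+1}K\delta).
\]
Choose $K$ so that $C\sum_ie^{-c4^iK^2}2^{i+1}K\le c_0/2$, and decrease
$\alpha\le1$ so that $(1-c_0)K^\alpha\le1-c_0/2$. The bound
$\omega(\delta)\le b(2\delta/\rho)^\alpha$ is trivial for $\delta>\rho/2$. By
induction on $n$ it holds for $\delta>K^{-n}\rho/2$, and hence for all $\delta$.

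It follows that there is a continuous function $q(z,\cdot)$ on $\{t>s\}$ which
agrees with $g_t$ $W_t$-a.e.\ for every $t>s$, and that it satisfies the part of
(\ref{hold}) concerning $\zeta'$. The part concerning $z'$ holds for
$W_t$-a.e.\ $y$ by Theorem \ref{KS}(ii) and (\ref{diag}). The identities
(\ref{CK}) hold for $W_t$-a.e.\ $y$ by (\ref{inv}) and the Markov property.
Since $W_t$ has full support, all these relations and (\ref{gauss}) extend to
every $y$ by continuity.
\end{proof}

By (\ref{gauss}) and (\ref{vol}), the function $q(z,\cdot)$ is continuous except
at $z$, and it is bounded outside every neighbourhood of $z$. Since $q(z,z)=0$,
it is lower semicontinuous everywhere. The same is true of $q(\cdot,\zeta)$.

\begin{lemma}\label{ratio}
There are $c_1,C_1>0$ and $K\ge1$, depending only on $d,\nu$, with the following
properties. Let $z=(s,x)$, $\zeta=(t,y)$, $r^2=t-s>0$ and $D=|x-y|^2/r^2$.
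\begin{enumerate}
\item[\rm(i)] If $|z'-z|\le c_1re^{-C_1D}$, then $q(z',\zeta)\ge q(z,\zeta)/2$.
If $|\zeta'-\zeta|\le c_1re^{-C_1D}$, then $q(z,\zeta')\ge q(z,\zeta)/2$.
\item[\rm(ii)] If $\eta=(\theta,w)$ and $R^2=\theta-t\ge Kr^2$, then
\[
q(z,\eta)\ge c\,(r/R)^N\exp\big(cD-C|w-y|^2/R^2\big)\,q(z,\zeta).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from (\ref{hold}) and the lower bound in (\ref{gauss}). In (ii)
we have $R^2\le\theta-s\le2R^2$ and
\[
\frac{|w-x|^2}{\theta-s}\le\frac{2|w-y|^2}{R^2}+\frac{2D}{K}.
\]
Divide the lower bound for $q(z,\eta)$ by the upper bound for $q(z,\zeta)$, use
(\ref{vol}), and take $K$ large enough to absorb the term $2D/K$.
\end{proof}

\subsection{Capacity and equilibrium measures}

For a Borel measure $\mu$ on $\R^{d+1}$ put
$U\mu(z)=\int q(z,\zeta)\,\mu(d\zeta)$.
\medskip\\
{\em Definition.} The measure $\mu$ is admissible if $U\mu\le1$ on $\R^{d+1}$.
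The capacity of a Borel set $A$ is
\[
\Cp(A)=\sup\{\mu(A):\mu\mbox{ is admissible}\}.
\]

It is immediate that $\Cp$ is monotone, countably subadditive and continuous
along increasing sequences of sets. If $z=(s,x)$, then
$q((s-2r^2,x),\cdot)\ge c/v(z,r)$ on $Q(z,r)$. Hence
\begin{equation}\label{capQ}
\Cp(Q(z,r))\le Cv(z,r),
\end{equation}
and in particular admissible measures are Radon measures.

\begin{proposition}\label{equi}
Let $F\subset\R^{d+1}$ be compact.
\begin{enumerate}
\item[\rm(i)] If $\mu$ is admissible and carried by $F$, then $U\mu\le e_F$
outside $F$.
\item[\rm(ii)] There is an admissible measure $\mu_F$ carried by $F$ such that
$U\mu_F=e_F$ outside $F$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G_m$ be the open $1/m$-neighbourhood of $F$. For $z\notin F$, both
$e_{G_m}(z)$ and $e_{\overline G_m}(z)$ decrease to $e_F(z)$, because $F$ is
compact and the paths are continuous.

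(i) Let $z=(s,x)\notin\overline G_m$, and let $T$ be the hitting time of
$\overline G_m$. If $\zeta=(t,y)\in F$ and $t>s$, then by (\ref{CK}) the process
$q(Z_\theta,\zeta)$, $s\le\theta<t$, is a continuous $P_z$-martingale. It is
bounded up to time $T$, and on $\{T\ge t\}$ it tends to zero as
$\theta\uparrow t$. Thus
\[
q(z,\zeta)=E_z[q(Z_T,\zeta);T<\infty],
\]
which is trivially true for $t\le s$ as well. Integrating with respect to $\mu$
gives $U\mu(z)\le e_{\overline G_m}(z)$. It remains to let $m\to\infty$.

(ii) Fix $m$, write $G=G_m$, and consider the penalized problem with obstacle
$\mathbf 1_G$. Its solution and its reaction measure are
\[
u_n(z)=1-E_z\exp\Big(-n\int_s^\infty\mathbf 1_G(Z_t)\,dt\Big),\qquad
d\mu_n=n(1-u_n)\mathbf 1_G\,W_t(dy)\,dt .
\]
By the Markov property,
\[
u_n(z)=E_z\int_s^\infty n\mathbf 1_G(Z_t)(1-u_n(Z_t))\,dt=U\mu_n(z).
\]
Hence $\mu_n$ is admissible, and its mass is at most $\Cp(G_1)<\infty$. Since
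$G$ is open, $u_n\uparrow e_G$. Let $\mu^m$ be a weak limit point of
$(\mu_n)$. It is carried by $\overline G_m$, and it is admissible by the lower
semicontinuity of $q(z,\cdot)$. For $z\notin\overline G_m$ the function
$q(z,\cdot)$ is continuous on $\overline G_m$, so $U\mu^m(z)=e_{G_m}(z)$. By the
same argument, any weak limit point of $(\mu^m)$ can be taken as $\mu_F$.
\end{proof}

\section{Hitting probabilities and regularity of boundary points}

We work at a fixed point $z_0$, and after a translation we may assume that
$z_0=(0,0)$. We write $P=P_{z_0}$, $E=E_{z_0}$ and $h=q(z_0,\cdot)$. The
function $h$ is positive and continuous on $\{t>0\}$.

The first lemma deals with paths on which $h$ is small at first and large later.

\begin{lemma}\label{up}
\begin{enumerate}
\item[\rm(i)] Let $F\subset\{t>0\}$ be a compact set on which $h\le M$, and let
$T$ be its hitting time. Then $E[q(Z_T,\eta);T<\infty]\le M$ for every
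$\eta\in\R^{d+1}$.
\item[\rm(ii)] $h(Z_t)\to\infty$ as $t\downarrow0$, $P$-a.s.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal G_s=\sigma(X_\theta:\theta\ge s)$ and $0<s<s'$. By the Markov
property, the conditional law of $X_s$ given $\mathcal G_{s'}$ is
\[
h(Z_{s'})^{-1}\,h(s,x)\,q((s,x),Z_{s'})\,W_s(dx).
\]
The first identity in (\ref{CK}) therefore gives
$E[1/h(Z_s)\mid\mathcal G_{s'}]=1/h(Z_{s'})$. Fix $t>0$ and a continuous
$g\ge0$ with compact support. Under the finite measure $g(X_t)\,dP$, the process
$1/h(Z_s)$, $0<s\le t$, is a continuous reverse martingale, and its integral is
$\int g\,dW_t$. Doob's maximal inequality yields
\begin{equation}\label{doob}
P\big(X_t\in dy,\ h(Z_s)\le M\mbox{ for some }s\in(0,t]\big)\le M\,W_t(dy).
\end{equation}

By the strong Markov property,
\[
P(X_t\in dy,\,T<t)=E[q(Z_T,(t,y));T<\infty]\,W_t(dy).
\]
Hence the inequality in (i) holds at $\eta=(t,y)$ for $W_t$-a.e.\ $y$. Its
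left-hand side is lower semicontinuous by Fatou's lemma, and $W_t$ has full
support, so it holds for every $y$. For $t\le0$ it is trivial.

By (\ref{doob}) and (\ref{dbl}), for $t\le\rho^2$ we have
\[
P\big(h(Z_s)\le M\mbox{ for some }s\in(0,t]\big)
\le P(|X_t|\ge\rho)+CM\,W_0(B(0,\rho)).
\]
Letting $t\downarrow0$ and then $\rho\downarrow0$ proves (ii).
\end{proof}

We turn to paths on which $h$ is large at first and small later. Such paths are
not rare, because $h$ decreases as the process moves away from $z_0$. We show,
however, that a large drop is unlikely to occur before the influence of the
starting point has faded. For $\zeta=(t,y)$ with $t>0$ and for $j\ge2$ put
\[
S(\zeta,j)=\{\eta:h(\eta)\le e^{-j}h(\zeta),\ q(\zeta,\eta)>2h(\eta)\}.
\]

\begin{lemma}\label{down}
For every compact $F\subset S(\zeta,j)$ we have $e_F(\zeta)\le Ce^{-cj}$.
\end{lemma}
\begin{proof}
Let $\eta=(\theta,w)\in S(\zeta,j)$. Then $\theta>t$, because
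$q(\zeta,\eta)>0$. We show that $w$ is so far from $y$ that (\ref{exit}) can be
summed over all dyadic ranges of $\theta-t$. Let $K,c_1,C_1$ be as in Lemma
\ref{ratio}.
\medskip\\
{\em Step 1. The range $\theta-t\le4Kt$.} Put $r_i=2^{-i}\sqrt t$ for $i\ge0$.
Let $\pi_i$ be the law of $Z_{t-r_i^2}$ under $P$, conditioned on $Z_t=\zeta$.
Explicitly, $\pi_0=\delta_{z_0}$, and for $i\ge1$ and $\xi=(t-r_i^2,x)$,
\[
\pi_i(d\xi)=h(\zeta)^{-1}h(\xi)\,q(\xi,\zeta)\,W_{t-r_i^2}(dx).
\]
By (\ref{CK}), $\pi_i$ is a probability measure and
\begin{equation}\label{bridge}
\frac{h(\eta)}{h(\zeta)}=\int\frac{q(\xi,\eta)}{q(\xi,\zeta)}\,\pi_i(d\xi),
\qquad i\ge0 .
\end{equation}
Let $D_i$ be a median of $|x-y|^2/r_i^2$ under $\pi_i$, and put
\[
\rho=\max_{i\ge0}\,c_1r_ie^{-C_1D_i}>0 .
\]
The maximum is attained, since $r_i\to0$. We use (\ref{bridge}) twice, once on
each side of the median.

First, suppose that $|\eta-\zeta|\le\rho$, and let $i$ be a maximizing index.
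Apply Lemma \ref{ratio}(i) to the points $\xi$ with $|x-y|^2/r_i^2\le D_i$. We
get $h(\eta)\ge h(\zeta)/4$, which is impossible because $e^{-j}<1/4$. Therefore
\begin{equation}\label{far}
|\eta-\zeta|>\rho .
\end{equation}

Secondly, choose $i\ge0$ such that $Kr_i^2\le\theta-t\le4Kr_i^2$. Apply Lemma
\ref{ratio}(ii) to the points $\xi$ with $|x-y|^2/r_i^2\ge D_i$. We get
\[
e^{-j}\ge h(\eta)/h(\zeta)\ge c\exp\big(cD_i-C|w-y|^2/r_i^2\big),
\]
that is,
\begin{equation}\label{dist1}
|w-y|^2/r_i^2\ge c(j+D_i)-C .
\end{equation}
If $r_i\le\rho/(2\sqrt K)$, then $\theta-t\le\rho^2$, so $|w-y|>\rho$ by
(\ref{far}). In this case $|w-y|^2/r_i^2\ge|\log(r_i/\rho)|$. If
$r_i>\rho/(2\sqrt K)$, then the inequality $c_1r_ie^{-C_1D_i}\le\rho$ gives
$|\log(r_i/\rho)|\le C(1+D_i)$. In both cases (\ref{dist1}) yields
\[
|w-y|^2/r_i^2\ge c\big(j+|\log(r_i/\rho)|\big)-C .
\]
By (\ref{exit}), the $P_\zeta$-probability of meeting $F$ during
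$(t,t+4Kt]$ is therefore at most
\[
C\sum_{i\ge0}\exp\big(-cj-c|\log(r_i/\rho)|\big)\le Ce^{-cj}.
\]
The last constant does not depend on $\rho$, because the $r_i$ form a geometric
sequence.
\medskip\\
{\em Step 2. The range $\theta-t\ge4Kt$.} Put
\[
R^2=\theta-t,\qquad \sigma=\log(R/\sqrt t)>0,\qquad M=|y|^2/t,\qquad
D=|w-y|^2/R^2 .
\]
Lemma \ref{ratio}(ii) with $z=z_0$ gives
$e^{-j}\ge c\exp(cM-N\sigma-CD)$, and hence
\begin{equation}\label{long1}
j+M\le C(1+\sigma+D).
\end{equation}
Next, apply Lemma \ref{ratio}(i) to the kernel $q(\zeta,\eta)$, with $z_0$ as
the displaced first argument. Since $q(z_0,\eta)<q(\zeta,\eta)/2$, we must have
$|\zeta|>c_1Re^{-C_1D}$. But $|\zeta|^2\le t(1+M)$, so
\[
\sigma\le C(1+D)+\tfrac12\log(1+M).
\]
By (\ref{long1}), $\log(1+M)\le C+\sigma+D$. Consequently
$\sigma\le C(1+D)$, and by (\ref{long1}) again,
\[
D\ge c(j+\sigma)-C .
\]
If $4^iKt\le R^2\le4^{i+1}Kt$ with $i\ge1$, then $\sigma\ge i\log2$. By
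(\ref{exit}), the probability of meeting $F$ in the corresponding time interval
is at most $Ce^{-c(j+i)}$. Summing over $i$ completes the proof.
\end{proof}

We can now prove (\ref{hit}). Recall that $I$ is defined by (\ref{defI}).

\begin{theorem}\label{hitting}
There is $c=c(d,\nu)>0$ such that for every $z_0\in\R^{d+1}$ and every
$\sigma$-compact $A\subset\R^{d+1}$,
\[
c\min\{1,I(z_0,A)\}\le e_A(z_0)\le I(z_0,A).
\]
\end{theorem}
\begin{proof}
Both $e_A(z_0)$ and $I(z_0,A)$ depend only on $A\cap\{t>0\}$, and both are
continuous along increasing sequences of sets. So we may assume that $A$ is a
compact subset of $\{t>0\}$. The upper bound follows from Proposition
\ref{equi}(ii):
\[
e_A(z_0)=\int h\,d\mu_A=\int_0^\infty\mu_A(h\ge r)\,dr\le I(z_0,A).
\]

For the lower bound put $F_k=A\cap\{2^k\le h\le2^{k+1}\}$, $k\in\mathbb Z$.
These sets are compact, and only finitely many are nonempty. Let $T_k$ be the
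hitting time of $F_k$, and put $\mu_k=\mu_{F_k}$, $p_k=P(T_k<\infty)$ and
$\Sigma=\sum_kp_k$. By Proposition \ref{equi},
\begin{equation}\label{pk}
p_k=\int h\,d\mu_k,\qquad 2^k\mu_k(F_k)\le2^k\Cp(F_k)\le p_k .
\end{equation}
Hence, by subadditivity,
\begin{equation}\label{IS}
I(z_0,A)\le\sum_k2^k\sum_{l\ge k}\Cp(F_l)\le2\Sigma .
\end{equation}

Let $l\ge k+4$, so that $F_k$ and $F_l$ are disjoint. We consider the two orders
in which these sets can be visited. By the strong Markov property, Proposition
\ref{equi}(ii), Lemma \ref{up}(i) and (\ref{pk}),
\begin{align}
P(T_k<T_l<\infty)&\le E[e_{F_l}(Z_{T_k});T_k<\infty]
=\int E[q(Z_{T_k},\eta);T_k<\infty]\,\mu_l(d\eta)\notag\\
&\le2^{k+1}\mu_l(F_l)\le2^{k+1-l}p_l .\label{ord1}
\end{align}

For the other order, fix $\zeta\in F_l$ and put $j=(l-k-1)\log2\ge2$. On $F_k$
we have $h\le e^{-j}h(\zeta)$. Thus $q(\zeta,\cdot)\le2h$ on
$F_k\setminus S(\zeta,j)$, and
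\[
e_{F_k}(\zeta)=\int q(\zeta,\eta)\,\mu_k(d\eta)
\le2p_k+\int_{S(\zeta,j)}q(\zeta,\eta)\,\mu_k(d\eta).
\]
Let $F$ be a compact subset of $F_k\cap S(\zeta,j)$. The restriction of $\mu_k$
to $F$ is admissible, so Proposition \ref{equi}(i) and Lemma \ref{down} give
\[
\int_Fq(\zeta,\eta)\,\mu_k(d\eta)\le e_F(\zeta)\le Ce^{-cj}.
\]
By inner regularity of $\mu_k$, the same bound holds for the integral over
$S(\zeta,j)$. The strong Markov property at $T_l$ now yields
\begin{equation}\label{ord2}
P(T_l<T_k<\infty)\le p_l\big(2p_k+Ce^{-c(l-k)}\big).
\end{equation}

Combining (\ref{ord1}) and (\ref{ord2}) we obtain
\[
P(T_k<\infty,\,T_l<\infty)\le2p_kp_l+Ce^{-c(l-k)}p_l .
\]
After enlarging $C$, this is also true for $0\le l-k\le3$. Let $Y$ be the number
of indices $k$ with $T_k<\infty$. Then $EY=\Sigma$ and
$EY^2\le2\Sigma^2+C\Sigma$. By the Cauchy--Schwarz inequality,
\[
e_A(z_0)=P(Y>0)\ge\frac{\Sigma}{2\Sigma+C}.
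\]
Together with (\ref{IS}) this proves the theorem.
\end{proof}

In particular, a $\sigma$-compact set is polar for $Z$ if and only if its
capacity is zero. We now prove the main result.

\begin{theorem}\label{wiener}
Assume (\ref{ell}) and fix any diffusion associated with $\LL$. Let
$\Omega\subset\R^{d+1}$ be bounded and open, let $z_0=(t_0,x_0)\in\partial\Omega$
and let $\lambda>1$. The following conditions are equivalent.
\begin{enumerate}
\item[\rm(i)] $H_\Omega\varphi(z)\to\varphi(z_0)$ as $\Omega\ni z\to z_0$, for
every $\varphi\in C(\partial\Omega)$.
\item[\rm(ii)] $P_{z_0}(\tau=t_0)=1$.
\item[\rm(iii)]
$\displaystyle\int_1^\infty\Cp\big(\{\zeta\notin\Omega:q(z_0,\zeta)\ge r\}\big)
\,dr=\infty$.
\item[\rm(iv)] The series in (\ref{test}) diverges.
\end{enumerate}
\end{theorem}
\begin{proof}
As before, $z_0=(0,0)$. By the zero-one law, $P(\tau=0)$ equals $0$ or $1$.
\medskip\\
{\em Step 1. (i) and (ii) are equivalent.} Assume (ii) and fix $\delta>0$. For
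$0<t_1<\delta$ and $z=(s,x)$ with $s<t_1$ put
\[
g_{t_1}(z)=P_z\big(Z_t\notin\Omega\mbox{ for some }t\in(t_1,\delta)\big).
\]
This function is continuous at $z_0$, by the Markov property and Theorem
\ref{KS}(ii). Moreover, $g_{t_1}(z_0)\uparrow1$ as $t_1\downarrow0$. Hence
$P_z(\tau<\delta)\to1$ as $z\to z_0$. As $\delta$ is arbitrary, (\ref{exit})
shows that the $P_z$-law of $Z_\tau$ converges weakly to $\delta_{z_0}$. This is
(i).

If (ii) fails, then $\tau>0$ $P$-a.s. Let $\varphi(\zeta)=|\zeta|$. By the
Markov property,
\[
E[\varphi(Z_\tau);\tau>t]=E[H_\Omega\varphi(Z_t);\tau>t].
\]
As $t\downarrow0$, the left-hand side tends to $E\varphi(Z_\tau)>0$. Under (i),
the right-hand side would tend to zero. So (i) fails.
\medskip\\
{\em Step 2. (ii) and (iii) are equivalent.} Let
$A_r=\{\zeta\notin\Omega:h(\zeta)\ge r\}$ for $r>0$. This set is
$\sigma$-compact. It is bounded by (\ref{gauss}) and (\ref{vol}), since
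$v(z_0,R)\to\infty$ as $R\to\infty$. Hence it has finite capacity.

The function $h$ is bounded on $\{t\ge\varepsilon\}$ for each $\varepsilon>0$.
Therefore a path which meets every $A_r$ has $\tau=0$. Conversely, by Lemma
\ref{up}(ii), almost every path with $\tau=0$ meets every $A_r$. Thus
\[
P(\tau=0)=\lim_{r\to\infty}e_{A_r}(z_0).
\]
On the other hand,
\[
I(z_0,A_r)=r\Cp(A_r)+\int_r^\infty\Cp(A_\rho)\,d\rho ,\qquad
r\Cp(A_r)\le2\int_{r/2}^r\Cp(A_\rho)\,d\rho .
\]
If the integral in (iii) is finite, then $I(z_0,A_r)\to0$, and $P(\tau=0)=0$ by
Theorem \ref{hitting}. If it is infinite, then $I(z_0,A_r)=\infty$ for all $r$.
Theorem \ref{hitting} then gives $P(\tau=0)\ge c$, so $P(\tau=0)=1$.
\medskip\\
{\em Step 3. (iii) and (iv) are equivalent.} Let $E_k$ be the $k$th set in
(\ref{test}). Condition (iii) means that
$\sum_{k\ge1}\lambda^k\Cp(A_{\lambda^k})=\infty$. It remains to multiply the
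inequalities
\[
\Cp(E_k)\le\Cp(A_{\lambda^k})\le\sum_{l\ge k}\Cp(E_l)
\]
by $\lambda^k$ and to sum over $k$.
\end{proof}

Since the constant in Theorem \ref{hitting} does not depend on the set, the test
has a quantitative form. For $z_0=(t_0,x_0)\in\partial\Omega$ and $0<r<R$ put
\[
J(r,R)=I\big(z_0,\{(t,y)\notin\Omega:r^2\le t-t_0\le R^2\}\big).
\]

\begin{corollary}\label{modulus}
If $\varphi\in C(\partial\Omega)$, $z\in\Omega$ and $|z-z_0|\le r<R$, then
\[
|H_\Omega\varphi(z)-\varphi(z_0)|\le
\sup_{\zeta\in\partial\Omega,\,|\zeta-z_0|\le R}|\varphi(\zeta)-\varphi(z_0)|
+C\|\varphi\|_\infty\,e^{-cJ(r,R)} .
\]
\end{corollary}
\begin{proof}
Let $z_0=(0,0)$. Subadditivity of the capacity gives
$J(r,R)\le J(r,\rho)+J(\rho,R)$ for $r<\rho<R$. We also have
\begin{equation}\label{slab}
J(\rho,2\rho)\le C,\qquad\rho>0 .
\end{equation}
Indeed, on the slab $\rho^2\le t\le4\rho^2$ we have
$h\le be^{-c|y|^2/\rho^2}$ with $b=C/v(z_0,\rho)$. The part of the slab where
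$h\ge2^{-m}b$ lies in $Q(z_0,C\rho\sqrt{1+m})$. By (\ref{capQ}) and (\ref{vol})
its capacity is at most $C(1+m)^{N/2}/b$, and (\ref{slab}) follows by summing
over $m\ge0$.

Let $L\ge4$, $\rho'>L\rho$ and $J(L\rho,\rho')\ge1$. Put
$A=\{(t,y)\notin\Omega:L^2\rho^2\le t\le\rho'^2\}$. By Theorem \ref{hitting},
$e_A(z_0)\ge c_0$, where $c_0=c_0(d,\nu)>0$. Let $|z'|\le\rho$. Theorem
\ref{KS}(ii), applied at time $L^2\rho^2/2$, gives
$e_A(z')\ge c_0-CL^{-\alpha}$. By (\ref{exit}), the $P_{z'}$-probability of
leaving $Q(z_0,L\rho')$ by time $\rho'^2$ is at most $Ce^{-cL^2}$. Hence we can
fix $L=L(d,\nu)$ so that
\begin{equation}\label{block}
P_{z'}\big(Z\mbox{ meets }A\mbox{ before leaving }Q(z_0,L\rho')\big)\ge c_0/2,
\qquad|z'|\le\rho .
\end{equation}

Put $\rho_0=r$. Given $\rho_i<\infty$, let $\rho_i'$ be the least number of the
form $2^mL\rho_i$, $m\ge1$, with $J(L\rho_i,\rho_i')\ge1$, and put
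$\rho_{i+1}=L\rho_i'$. If there is no such number, put $\rho_{i+1}=\infty$. By
(\ref{slab}) and minimality, $J(\rho_i,\rho_{i+1})\le C$. So if $n$ is the last
index with $\rho_n\le R$, then $J(r,R)\le C(n+1)$. Applying (\ref{block}) at the
starting time and at the exit times from
$Q(z_0,\rho_1),\dots,Q(z_0,\rho_{n-1})$, we get
\[
P_z(|Z_\tau|>R)\le(1-c_0/2)^n\le Ce^{-cJ(r,R)} .
\]
The assertion follows from (\ref{sol}).
\end{proof}

Finally, we return to the classical form (\ref{EG}) of the test.

\begin{corollary}\label{density}
Suppose that $P(z;t,dy)=p(z,(t,y))\,dy$, where for each $z=(s,x)$ the function
$p(z,\cdot)$ is positive and continuous on $\{t>s\}$ and vanishes elsewhere. Let
$\Cp_p$ be the capacity defined by the kernel $p$. Then $z_0\in\partial\Omega$
is regular if and only if
\[
\sum_{k\ge1}\lambda^k\Cp_p\big(\{\zeta\in Q(z_0,1)\setminus\Omega:
\lambda^k\le p(z_0,\zeta)\le\lambda^{k+1}\}\big)=\infty .
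\]
\end{corollary}
\begin{proof}
The ratio $p(z,\cdot)/q(z,\cdot)$ is positive and continuous on $\{t>s\}$, and
at each time $t$ it is a Lebesgue density of $W_t$. So these ratios are
restrictions of one positive continuous function $w$ on $\R^{d+1}$. A measure
$\mu$ is admissible for $p$ if and only if $w\mu$ is admissible for $q$. Hence,
on $Q(z_0,1)$, the functions $p(z_0,\cdot)$ and $h$ are comparable, and so are
the capacities $\Cp_p$ and $\Cp$. Moreover, $\{h\ge r\}\subset Q(z_0,1)$ for
large $r$. Therefore condition (iii) of Theorem \ref{wiener} is equivalent to
\[
\int_1^\infty\Cp_p\big(\{\zeta\in Q(z_0,1)\setminus\Omega:
p(z_0,\zeta)\ge r\}\big)\,dr=\infty .
\]
We conclude as in Step 3 of the proof of that theorem.
\end{proof}

The hypothesis of Corollary \ref{density} holds if $a$ has Dini mean oscillation
in $x$ and is merely measurable in $t$ (see \cite{DEK,DKL}). For this class the
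corollary closes the gap between the necessary and the sufficient condition of
\cite{JKL}.

\end{document}
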